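\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{examples}[lemma]{Examples}
\numberwithin{equation}{section}

\begin{document}

\title[A lower bound for Hodge numbers]
{Saito's distribution as a lower bound for Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
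The Hodge numbers of a projective manifold $X$ of dimension $n$ are compared
with K. Saito's continuous distribution. If the cotangent bundle is globally
generated, the numbers $|\chi(\Omega^i)|$ dominate this distribution, and even
the Eulerian distribution, in the convex order. In particular
$|e(X)|\leq (n+1)!\,\chi(K_X)$, which is sharp. An inequality
$K_X^n\leq C_n\chi(K_X)$ of Miyaoka--Yau type follows in every dimension.
Up to terms which come from a hyperplane section, the same inequalities hold
for all projective manifolds.
\end{abstract}

\maketitle

\tableofcontents

\section{Questions and results}\label{c1}

\noindent
To a compact complex manifold $X$ of dimension $n\geq 1$ belong the integers
$\chi_i=(-1)^i\chi(\Omega^i)$, $0\leq i\leq n$. They satisfy
$\chi_i=\chi_{n-i}$, and their sum is the Euler number $e(X)$.
Br\'elivet and Hertling \cite{BH} regard them as a distribution, parallel to
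the spectral numbers of a singularity. They form the series
\begin{align}
V^{mfd}(X)&=\sum_{i=0}^n\chi_i\,e^{t(i-n/2)},\label{1.1}\\
\Gamma^{Ber}(V^{mfd}(X),n)&=V^{mfd}(X)\cdot
\left(\frac{t/2}{\sinh(t/2)}\right)^n,\label{1.2}
\end{align}
which generate the moments and the {\it Bernoulli moments}.
In \eqref{1.2} one divides by the Laplace transform of K. Saito's distribution
\cite{SK}, the law of a sum of $n$ independent variables which are uniform on
$[-\frac12,\frac12]$.

For singularities, Saito expected his distribution to be a bound, and the
conjectures in \cite{BH} were an attempt to make this precise.
(The strong one contains Hertling's variance conjecture, which has recently
been disproved \cite{BKL}.) For manifolds, \cite{BH} leaves open what the
comparison \eqref{1.2} means. We will show that Saito's distribution is a
{\it lower} bound for the spread of Hodge numbers, and that its discrete
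version is the sharp bound.

The discrete version is the {\it Eulerian distribution}
\begin{equation}\label{1.3}
E_i:=\operatorname{vol}\{u\in[0,1]^{n+1}\ |\ i\leq u_1+\dots+u_{n+1}<i+1\},
\quad 0\leq i\leq n.
\end{equation}
It is symmetric, and $E_0=1/(n+1)!$. It is classical that the $(n+1)!E_i$ are
the Eulerian numbers, that is,
\begin{equation}\label{1.4}
(n+1)!\sum_{i=0}^n E_iy^i=(1-y)^{n+2}\sum_{j\geq0}(j+1)^{n+1}y^j.
\end{equation}
Let $s\in\R$ be fixed and let $u$ be uniform on $[0,1]$. Then
$\lfloor s+u\rfloor$ takes only the integer values next to $s$ and has mean $s$.
Therefore every convex function $\varphi:[0,n]\to\R$ satisfies
\begin{equation}\label{1.5}
\sum_{i=0}^n\varphi(i)E_i\ \geq\ \int_{[0,1]^n}\varphi(u_1+\dots+u_n)\,du,
\end{equation}
with equality if $\varphi$ is affine between consecutive integers.

From now on $X$ is a connected complex projective manifold, and
$q=\dim H^0(X,\Omega^1)$. We write $a_+=\max(a,0)$ and
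\begin{equation}\label{1.6}
h_i:=\min_{Q\in\Pic^0(X)}\dim H^i(X,\Omega^{n-i}\otimes Q)\ \leq\ h^{n-i,i}(X).
\end{equation}
A zero $x$ of a holomorphic 1-form is called {\it good} if it is nondegenerate
(isolated and of multiplicity one) and if the global 1-forms span the cotangent
space at $x$. The main result is the following.

\begin{theorem}\label{t1.1}
Suppose that some holomorphic 1-form on $X$ has $d\geq1$ good zeros.
Its other zeros may be arbitrary.

a) For every integer $k\geq1$
\begin{equation}\label{1.7}
\sum_{i=0}^n(k-i)_+\,h_i\ \geq\ d\cdot\sum_{i=0}^n(k-i)_+\,E_i .
\end{equation}

b) One has
\begin{equation}\label{1.8}
(n+1)!\cdot\chi(K_X)\ \geq\ d .
\end{equation}

c) The inequality \eqref{1.8} is strict if $n\geq2$ and $q\geq n+2$.
\end{theorem}

Parts a) and b) are proved in the chapters \ref{c2} and \ref{c3}, and part c)
in chapter \ref{c4}. The theorem applies to a resolution $X$ of any subvariety
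of general type of an abelian variety. There one can take for $d$ the degree
of the Gauss map of the conormal variety.

If $\Omega^1$ is globally generated, for example if $X$ is a submanifold of an
abelian variety, then $h_i=(-1)^n\chi_i$ by generic vanishing \cite{GL1}, and
$\sum_ih_i=|e(X)|$. In this case theorem \ref{t1.1} controls the whole
distribution.

\begin{theorem}\label{t1.2}
Suppose that $\Omega^1$ is globally generated.

a) Every convex function $\varphi:[0,n]\to\R$ satisfies
\begin{equation}\label{1.9}
\sum_{i=0}^n\varphi(i)\,(-1)^n\chi_i\ \geq\ |e(X)|\sum_{i=0}^n\varphi(i)E_i .
\end{equation}

b) If $e(X)\neq0$, then $\Gamma^{Ber}(V^{mfd}(X),n)(t)/e(X)\geq1$ for all $t\in\R$.

c) One has $|e(X)|\leq(n+1)!\,\chi(K_X)$. If $n\geq2$ and $e(X)\neq0$, equality
holds if and only if $q=n+1$, and then $\chi_i=e(X)E_i$ for all $i$.
\end{theorem}

\begin{theorem}\label{t1.3}
Suppose that $\Omega^1$ is globally generated, and put
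$C_n=(n+1)!\left(\frac{n(3n-1)}{2}\right)^n$.

a) Every Chern number of $\Omega^1$ lies between $0$ and $C_n\chi(K_X)$.
In particular
\begin{equation}\label{1.10}
K_X^n\ \leq\ C_n\cdot\chi(K_X).
\end{equation}

b) Among these manifolds, those of general type with given $n$ and $\chi(K_X)$
have only finitely many deformation types.

c) If $X$ is of general type, its canonical map has degree at most $(n+1)C_n$.
\end{theorem}

Both theorems are proved in chapter \ref{c5}. The last result needs no
assumption on $X$ at all. For $X\subset\P^N$ let $X_i$ be a general linear
section of dimension $i$, so that $X_n=X$. Put
\begin{equation}\label{1.11}
\eta'=\sum_{i=0}^{n-1}|\chi(\OO_{X_i})|,\qquad \eta=\eta'+|\chi(\OO_X)|.
\end{equation}
The $\chi(\OO_{X_i})$ are the coefficients of the Hilbert polynomial
$\chi(\OO_X(m))=\sum_j\chi(\OO_{X_{n-j}})\binom{m+j-1}{j}$, and $\eta'$ depends
only on a hyperplane section.

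\begin{theorem}\label{t1.4}
For each $n$ there is a constant $C_n'$ such that the following holds for
all $N$ and all projective manifolds $X\subset\P^N$ of dimension $n$.

a) All Betti numbers and Chern numbers of $X$ have absolute value at most
$C_n'\eta$.

b) Every convex function $\varphi:[0,n]\to[0,1]$ satisfies
\begin{equation}\label{1.12}
\sum_{i=0}^n\varphi(i)\,h^{n-i,i}(X)\ \geq\
b_n(X)\sum_{i=0}^n\varphi(i)E_i\ -\ C_n'\eta'.
\end{equation}
In particular $b_n(X)\leq(n+1)!\,(h^{n,0}(X)+C_n'\eta')$.
\end{theorem}

This is proved in chapter \ref{c6}. Thus the Hilbert polynomial bounds the
Betti numbers and the Chern numbers {\it linearly}. And up to the error term,
no projective manifold has more concentrated middle Hodge numbers than a
hypersurface of large degree.

\begin{remarks}\label{t1.5}
i) If $\Omega^1$ is globally generated, the signs of the $\chi_i$ were known
\cite{GL1}. So were the inequality $\chi(K_X)>0$ in the case of general type
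\cite{Zh}\cite{EL} and, without irregular fibrations, the inequality
$\chi(K_X)\geq q-n$ \cite{PP}. For $n\leq3$, \eqref{1.9} reduces to the
positivity of a Schur class. For $n\leq4$ an inequality of the shape
\eqref{1.10} follows from the Miyaoka--Yau inequality, see \cite[\S2.1]{AMW}.
We know of no earlier bound of $e(X)$ or $K_X^n$ by $\chi(K_X)$ for these
manifolds which is valid in all dimensions. Theorem \ref{t1.3} c) is an analogue
of results for surfaces \cite{Be} and Gorenstein minimal threefolds \cite{Ha}.
That smooth divisors in abelian varieties have Eulerian Hodge numbers is used
in \cite{LS}.

ii) The closest earlier work concerns the Durfee--Saito inequality
$(n+1)!\,p_g<\mu$ for hypersurface singularities. Du (see the account in
\cite[\S1.2]{LYZ}) and Liu, Yau and Zhang \cite{LYZ} treat it by reduction
modulo $p$. In \cite{LYZ} the order of differential operators is compared with
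the order of poles, and Eulerian numbers arise by integration over a cube.
Our count is of the same kind, but it is global and works in every codimension
and for every Hodge level. The use of the $p$-curvature of a twisted de Rham
complex goes back to \cite{OV}. The subcomplexes in lemma \ref{t3.1} are taken
from the proof of Mazur's theorem in \cite[\S8]{BO}.
\end{remarks}

\section{Twisted de Rham complexes}\label{c2}

\noindent
Let $\omega_1$ be a 1-form with good zeros $x_1,\dots,x_d$. Choose 1-forms
$\omega_2,\dots,\omega_{n+1}$ which give a basis of the cotangent space at
each $x_j$. Then $\omega_1,\dots,\omega_{n+1}$ are linearly independent, so
$q\geq n+1$. Complete them to a basis $\omega_1,\dots,\omega_q$ of
$W=H^0(X,\Omega^1)$. Any basis obtained in this way is called {\it adapted}.

Consider the set of $Q\in\Pic^0(X)$ with $\dim H^i(\Omega^{n-i}\otimes Q)>h_i$
for some $i$. It is a finite union of torsion translates of proper abelian
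subvarieties \cite{GL2}\cite{Si}. So it lies in a finite union $\Sigma$ of proper
algebraic subgroups. We fix $P\in\Pic^0(X)-\Sigma$ and an integrable algebraic
connection $\nabla$ on $P$. With variables $z=(z_1,\dots,z_q)$ we form the complex
\begin{equation}\label{2.1}
\CC=\Omega^\bullet\otimes P\otimes\C[z],\qquad
D=\nabla+\sum_{l=1}^qz_l\,\omega_l\wedge .
\end{equation}
Another basis of $W$ gives the same complex, after a linear change of $z$.

All sheaves are taken in the Zariski topology. Hypercohomology is computed with
the \v Cech complex of a finite affine covering. A cochain of total degree $n$
has in each chart a component in $\Omega^n\otimes P\otimes\C[z]$. We call these
its {\it top components}.

\begin{lemma}\label{t2.1}
For every large $m$ there are cocycles $\gamma_1,\dots,\gamma_d$ of $\CC$ of
total degree $n$ with the following properties. The top components of $\gamma_j$
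have degree $\leq m$ in $z$. Their coefficient of $z_1^m$ is nonzero at $x_j$
and zero at $x_{j'}$ for $j'\neq j$.
\end{lemma}

\noindent{\bf Proof:}
Let $T=\C[\lambda,w_2,\dots,w_q]$ and $\nn=(\lambda,w_2,\dots,w_q)$. Consider
the complex $\CC_T=\Omega^\bullet\otimes P\otimes T$ with the differential
$\lambda\nabla+(\omega_1+\sum_{l\geq2}w_l\omega_l)\wedge$.
Modulo $\nn$ it is the Koszul complex of $\omega_1$. So evaluation of
$n$-forms at the $x_j$ defines a map
\[
ev:\Hy^n(X,\CC_T/\nn)\to\bigoplus_j(\Omega^n\otimes P)|_{x_j}\cong\C^d .
\]

{\bf Claim:} The composition $\Hy^n(X,\CC_T)\to\C^d$ is surjective.

For any $M\geq1$ the complex $\CC_T/\nn^M$ is an iterated extension of Koszul
complexes, so it is exact outside the zero set of $\omega_1$. Let $U$ be the
complement in $X$ of the zeros other than the $x_j$. Apply the Mayer--Vietoris
sequence to $U$ and $X-\{x_1,\dots,x_d\}$. It shows that $\Hy^n(X,\CC_T/\nn^M)$
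maps onto
\[
\Hy^n(U,\CC_T/\nn^M)=\bigoplus_j\HH^n(\CC_T/\nn^M)_{x_j}.
\]
This space maps onto $\C^d$, because every germ in degree $n$ is a cocycle.

The \v Cech complex of $\CC_T$ consists of flat $T$-modules. Its cohomology is
finitely generated, by the spectral sequence with the terms
$H^b(\Omega^a\otimes P)\otimes T$. Hence it can be replaced, compatibly with
base change, by a complex $(L,\partial)$ of finitely generated projective modules.
By the Artin--Rees lemma, $\partial L^n\cap\nn^ML^{n+1}\subset\nn\,\partial L^n$
for large $M$. For such $M$ every cocycle modulo $\nn^M$ is congruent modulo
$\nn$ to a cocycle of $L$. This proves the claim.

Now take cocycles of $\CC_T$ which map to the standard basis of $\C^d$.
Substitute $\lambda=1/z_1$ and $w_l=z_l/z_1$, and multiply the components which
are $a$-forms by $z_1^{m-n+a}$. For large $m$ the results are polynomial in $z$.
They are cocycles of $\CC$ with the required properties. \hfill$\qed$

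\bigskip
We fix $m$ and the $\gamma_j$. It is essential that $m$ does not depend on the
prime in the next lemma.

\begin{lemma}\label{t2.2}
For every large prime $p$ the data above have a reduction over
$\F=\overline{\F}_p$, denoted by the same letters, with the following properties.

a) $X$ is smooth, projective and connected, the $\omega_l$ are closed and form a
basis of $H^0(X,\Omega^1)$, and $\nabla$ is integrable.

b) The $x_j$ are distinct nondegenerate zeros of $\omega_1$, the basis is adapted,
and the $\gamma_j$ are as in lemma \ref{t2.1}.

c) Every line bundle $Q$ with $Q^{\otimes p}\cong P$ satisfies
$\dim H^i(\Omega^{n-i}\otimes Q)\leq h_i$ for all $i$. Here the $h_i$ are still
the numbers \eqref{1.6} of the complex manifold.
\end{lemma}

\noindent{\bf Proof:}
The finitely many data are defined over a finitely generated subring of $\C$.
Such a ring has a homomorphism to $\overline{\F}_p$ for each large $p$.
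After localizing the ring, a) and b) hold in all geometric fibers.

The relative $\Pic^\tau$ is of finite type \cite{Kl2}. So the torsion in the
N\'eron--Severi groups of the fibers is bounded, and after localizing, the
relative $\Pic^0$ is an abelian scheme. Localize once more, using semicontinuity.
Then in each fiber $\Sigma$ is a union of subgroups, $P\notin\Sigma$, and the
inequalities in c) hold for all $Q\in\Pic^0-\Sigma$.
Now let $Q^{\otimes p}\cong P$ with $p$ large. Then $Q\in\Pic^0$, and
$Q\notin\Sigma$ because $P\notin\Sigma$. \hfill$\qed$

\section{Characteristic $p$}\label{c3}

\noindent
We fix $k\geq1$ and a reduction as in lemma \ref{t2.2}. The proof of theorem
\ref{t1.1} a) and b) has four parts. In (A) we define a linear map $\rho$ on
$\Hy^n(X,\CC)$ by restriction to neighbourhoods of the points $x_j$.
Its rank is bounded from above in (B) and from below in (C).
In (D) the bounds are compared.

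\bigskip
{\bf (A)} Choose local coordinates $t_1,\dots,t_n$ and a local generator of $P$.
Write $\partial_i=\partial/\partial t_i$ and $\omega_l=\sum_ia_{li}dt_i$, and let
$\alpha=\sum_i\alpha_idt_i$ be the connection form of $\nabla$.
The components of $D$ are the commuting operators
\begin{equation}\label{3.1}
D_i=\partial_i+\alpha_i+\theta_i,\qquad\theta_i=\sum_{l=1}^qa_{li}z_l .
\end{equation}

We recall three standard facts, cf.\ \cite[\S\S5, 7]{Ka}. First,
$(\partial_i+f)^p=f^p+\partial_i^{p-1}(f)$. Second, the Cartier operator $C$ sends
a closed form $\sum f_idt_i$ to the form $\sum g_idt_i$ with
$g_i^p=-\partial_i^{p-1}f_i$. Third, $C(du/u)=du/u$ for units $u$.
By the last fact the local forms $\alpha-C\alpha$ glue. So there are constants
$b_{sl}\in\F$ with $\alpha-C\alpha=\sum_lb_{0l}\omega_l$ and
$C\omega_s=\sum_lb_{sl}\omega_l$. The first two facts now give
\begin{equation}\label{3.2}
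D_i^p=\sum_{l=1}^qa_{li}^p\,\psi_l,\qquad
\psi_l=z_l^p-\sum_{s=1}^qb_{sl}^pz_s+b_{0l}^p\ \in\F[z].
\end{equation}
The ring $\F[z]$ is free of rank $p^q$ over $\F[\psi_1,\dots,\psi_q]$.
A change of the basis of $W$ transforms the $\psi_l$ by an invertible constant
matrix.

Let $(\OO_j,\mm_j)$ be the local ring of $X$ at $x_j$. Take the $t_i$ in $\mm_j$
and put $\mm_j^{[p]}=(t_1^p,\dots,t_n^p)$. Define
\begin{equation}\label{3.3}
R_j=\OO_j[z]\Big/\Big(\sum_{i=1}^nD_i\OO_j[z]
+\big(\mm_j^{[p]},\psi_1^k,\psi_2,\dots,\psi_q\big)\OO_j[z]\Big).
\end{equation}
This is a quotient of the stalk $\HH^n(\CC)_{x_j}$. Taking germs of top components
gives a linear map
\begin{equation}\label{3.4}
\rho:\Hy^n(X,\CC)\to R_1\oplus\dots\oplus R_d .
\end{equation}

\bigskip
{\bf (B)} The upper bound comes from the Cartier isomorphism.

\begin{lemma}\label{t3.1}
$\operatorname{rank}\rho\leq p^q\sum_{i=0}^n(k-i)_+h_i$.
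\end{lemma}

\noindent{\bf Proof:}
Put $\zeta=\psi_1$ and $\KK=\CC/(\psi_2,\dots,\psi_q)\CC$. Multiplication by $\zeta$
is injective on the terms of $\KK$. The quotient $\KK/\zeta$ is the de Rham
complex of the vector bundle $P\otimes B$, where $B=\F[z]/(\psi_1,\dots,\psi_q)$
has dimension $p^q$. By \eqref{3.2} its connection has $p$-curvature zero.
By Cartier's theorems \cite[5.1 and 7.2]{Ka} it is the Frobenius pullback of a
vector bundle $\UU$, and
\begin{equation}\label{3.5}
\HH^a(\KK/\zeta)\cong\Omega^a\otimes\UU\qquad(0\leq a\leq n).
\end{equation}
(We use the absolute Frobenius. This does not affect dimensions over $\F$.)
A composition series of the $\F[z]$-module $B$ gives a horizontal filtration of
$P\otimes B$. It descends to a filtration of $\UU$ whose $p^q$ quotients are line
bundles $Q$ with $Q^{\otimes p}\cong P$. Lemma \ref{t2.2} c) yields
\begin{equation}\label{3.6}
\dim H^i(X,\HH^{n-i}(\KK/\zeta))\leq p^qh_i .
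\end{equation}

Any function $\varepsilon:\{0,\dots,n\}\to\N=\{0,1,\dots\}$ defines a subcomplex
$\KK_\varepsilon\subset\KK$ by
\[
\KK_\varepsilon^a=\{c\in\zeta^{\varepsilon(a)}\KK^a\ |\
Dc\in\zeta^{\varepsilon(a+1)}\KK^{a+1}\}\quad(a<n),\qquad
\KK^n_\varepsilon=\zeta^{\varepsilon(n)}\KK^n .
\]
Suppose that an index $a$ satisfies
\begin{equation}\label{3.7}
\varepsilon(a-1)=\varepsilon(a),\qquad\varepsilon(a+1)=\varepsilon(a)+1,
\end{equation}
where the first condition is omitted for $a=0$ and the second for $a=n$.
Let $\varepsilon'$ arise from $\varepsilon$ by raising the value at $a$ by one.
Then $\KK_\varepsilon/\KK_{\varepsilon'}$ is concentrated in the degrees $a-1$
and $a$. After division by $\zeta^{\varepsilon(a)}$, its term in degree $a$ is the
sheaf of $a$-cocycles of $\KK/\zeta$, and its term in degree $a-1$ maps
isomorphically onto the sheaf of $a$-coboundaries. So it is quasi-isomorphic to
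$\HH^a(\KK/\zeta)[-a]$, and \eqref{3.6} gives
\begin{equation}\label{3.8}
\dim\Hy^n(X,\KK_\varepsilon/\KK_{\varepsilon'})\leq p^qh_{n-a}.
\end{equation}

Put $\varepsilon_s(a)=(s-n+a)_+$, so that $\KK_{\varepsilon_0}=\KK$. One passes from
$\varepsilon_s$ to $\varepsilon_{s+1}$ by raising the values at
$a=(n-s)_+,\dots,n$, in this order, and \eqref{3.7} holds at each step. On the way
from $\varepsilon_0$ to $\varepsilon_k$ the value at $n-i$ is raised $(k-i)_+$ times.
Thus
\[
\dim\Hy^n(X,\KK/\KK_{\varepsilon_k})\leq p^q\sum_{i=0}^n(k-i)_+h_i .
\]
Finally, $\rho$ is induced by a map of complexes from $\CC$ to the skyscraper
sheaf $\bigoplus R_j$, placed in degree $n$. This map factors through
$\KK/\KK_{\varepsilon_k}$, because $\KK^n_{\varepsilon_k}=\zeta^k\KK^n$. \hfill$\qed$

\bigskip
{\bf (C)} For the lower bound we pass to leading forms in $z$.
Write $z'=(z_{n+2},\dots,z_q)$. The matrix $(a_{li})$ with $2\leq l\leq n+1$ is
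invertible over $\OO_j$. So the equations $\theta_i=0$ can be solved for
$z_2,\dots,z_{n+1}$, and $\OO_j[z]/(\theta_1,\dots,\theta_n)=\OO_j[z_1,z']$.
In this ring
\begin{equation}\label{3.9}
z_l\equiv y_lz_1\ \bmod (z')\quad(2\leq l\leq n+1),\qquad\text{where }
\sum_{l=2}^{n+1}a_{li}y_l=-a_{1i}.
\end{equation}
As $x_j$ is a nondegenerate zero, the $a_{1i}$ generate $\mm_j$. Hence
$y=(y_2,\dots,y_{n+1})$ is a regular system of parameters of $\OO_j$. Define
\begin{equation}\label{3.10}
G_j=\OO_j[z]\big/\big(\theta_1,\dots,\theta_n,\ t_1^p,\dots,t_n^p,\
z_1^{pk},\ z_{n+2}^p,\dots,z_q^p\big).
\end{equation}
The elements listed here form a regular sequence. The ring $G_j$ is free over
$\OO_j/\mm_j^{[p]}$. A basis consists of the monomials in $z_1$ and $z'$ in which
$z_1$ has exponent $<pk$ and the other variables have exponents $<p$.

\begin{lemma}\label{t3.2}
If $f\in\OO_j[z]$ has degree $\leq M$ and vanishes in $R_j$, then its homogeneous
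part of degree $M$ vanishes in $G_j$.
\end{lemma}

\noindent{\bf Proof:}
Let $T_s$ run through the commuting operators
\[
D_1,\dots,D_n,\ t_1^p,\dots,t_n^p,\ \psi_1^k,\ \psi_{n+2},\dots,\psi_q
\]
on $\OO_j[z]$, and let $J$ be the sum of their images. It is stable under
multiplication by $p$-th powers from $\OO_j$. For any $g\in\OO_j[z]$ it contains
$D_i^pg=\sum_la_{li}^p\psi_lg$. The terms with $l\geq n+2$ lie in $J$. So does the
term with $l=1$, because $a_{1i}^p\in\mm_j^{[p]}$. Inverting the matrix $(a_{li}^p)$,
we get $\psi_lg\in J$ for $2\leq l\leq n+1$. Therefore $R_j=\OO_j[z]/J$.

On leading forms, $T_s$ acts as multiplication by the corresponding element
$\sigma_s$ of the regular sequence in \eqref{3.10}. Write $f=\sum_sT_sf_s$ such that
$M'=\max_s(\deg f_s+\deg\sigma_s)$ is minimal. Let $\bar f_s$ be the part of $f_s$
of degree $M'-\deg\sigma_s$. Suppose that $M'>M$. Then $\sum\sigma_s\bar f_s=0$, so
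$\bar f_s=\sum_{s'}\sigma_{s'}g_{ss'}$ with an alternating matrix of homogeneous
elements $g_{ss'}$. Replace $f_s$ by $f_s-\sum_{s'}T_{s'}g_{ss'}$. This does not
change $f$, as the $T_s$ commute, but it lowers $M'$. So $M'\leq M$, and the lemma
follows. \hfill$\qed$

\bigskip
Write $\beta\in\N^q$ as $(\beta_1,\beta'',\beta')$, with
$\beta''=(\beta_2,\dots,\beta_{n+1})$ and $\beta'=(\beta_{n+2},\dots,\beta_q)$.
Call $\beta$ {\it admissible} if
\begin{equation}\label{3.11}
\beta_l<p\ \text{ for }l\geq2,\qquad\beta_1+|\beta''|+m<pk .
\end{equation}
Choose a chart at each of the points $x_1,\dots,x_d$. Let
$\bar\gamma_j\in G_1\oplus\dots\oplus G_d$ be given by the parts of degree $m$ of the
top components of $\gamma_j$ in these charts.

\begin{lemma}\label{t3.3}
Fix $M,s\in\N$. The elements $z^\beta\bar\gamma_j$ with $1\leq j\leq d$, $\beta$
admissible, $|\beta|=M$ and $|\beta''|<s$ are linearly independent in
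$\bigoplus_{j}G_j/\mm_j^sG_j$.
\end{lemma}

\noindent{\bf Proof:}
Consider a nontrivial relation $\sum c_{\delta,j}z^\delta\bar\gamma_j=0$. Among its
nonzero terms take those with $|\delta'|$ minimal, and among these one with
$|\delta''|$ minimal. Let $(\beta,j_0)$ be its index. We work in
$G_{j_0}/\mm_{j_0}^sG_{j_0}$. There $\bar\gamma_j\equiv u_jz_1^m$ modulo $(z')$, with
$u_j\in\OO_{j_0}$. By lemma \ref{t2.1} and \eqref{3.9}, $u_{j_0}$ is a unit and
$u_j\in\mm_{j_0}$ for $j\neq j_0$.

By \eqref{3.11} the monomial $(z')^{\beta'}z_1^{M+m-|\beta'|}$ belongs to the basis
of $G_{j_0}$. Only terms with $\delta'=\beta'$ contribute to its coefficient, and
\eqref{3.9} gives
\[
\sum_{j}\ \sum_{\delta:\,\delta'=\beta'}c_{\delta,j}\,y^{\delta''}u_j\ \in\
\mm_{j_0}^{[p]}+\mm_{j_0}^s .
\]
Expand the left hand side in the parameters $y$. The coefficient of $y^{\beta''}$
is $c_{\beta,j_0}u_{j_0}(x_{j_0})\neq0$, because $|\beta''|$ is minimal and because
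$\delta'$, $\delta''$ and $M$ determine $\delta$. But $y^{\beta''}$ does not lie in the
monomial ideal on the right hand side. This is a contradiction. \hfill$\qed$

\bigskip
{\bf (D)} The elements $\rho(z^\beta\gamma_j)$ with $\beta$ admissible and
$1\leq j\leq d$ are linearly independent. Indeed, in a nontrivial relation consider
the terms with $|\beta|$ maximal. By lemma \ref{t3.2} they give a relation between
the $z^\beta\bar\gamma_j$. This contradicts lemma \ref{t3.3} with $s=np$.

We count the admissible $\beta$ and apply lemma \ref{t3.1}. The result is
\begin{equation}\label{3.12}
d\cdot p^{q-n-1}\sum_{\beta''\in\{0,\dots,p-1\}^n}(pk-m-|\beta''|)_+\ \leq\
p^q\sum_{i=0}^n(k-i)_+h_i .
\end{equation}
Divide by $p^q$ and let $p\to\infty$. The left hand side tends to
\[
d\int_{[0,1]^n}(k-u_1-\dots-u_n)_+\,du=d\sum_{i=0}^n(k-i)_+E_i ,
\]
by the case of equality in \eqref{1.5}. This is theorem \ref{t1.1} a).

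For $k=1$ it reads $h_0\geq d/(n+1)!$. As $X$ has a good zero, its Albanese map is
generically finite. Then $H^i(K_X\otimes Q)=0$ for $i>0$ and general
$Q\in\Pic^0(X)$ \cite[Theorem 1]{GL1}, so $h_0=\chi(K_X)$. This is part b).
\hfill$\qed$

\section{The case of equality}\label{c4}

\noindent
Here we prove theorem \ref{t1.1} c). So let $n\geq2$ and $r:=q-n\geq2$.
We will add a positive multiple of $p^q$ further independent elements to those
of chapter \ref{c3}. The first step takes place over $\C$.

\bigskip
{\bf (I)} Let $X^\circ$ be the open set on which $W$ generates $\Omega^1$. For
$x\in X^\circ$ the tangent space $T_x$ is a subspace of $W^*$. Its annihilator
$N_x\subset W$ consists of the forms which vanish at $x$. The $N_x$ form a vector
bundle over $X^\circ$ whose total space has dimension $q$. The points which are a
good zero of some form make up a dense open subset $X^{\circ\circ}\subset X^\circ$.

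{\bf Claim:} There are $x_0,x\in X^{\circ\circ}$ with $\dim(T_{x_0}\cap T_x)\leq n-2$.

Otherwise any two of the $T_x$, $x\in X^{\circ\circ}$, meet in dimension $\geq n-1$.
By linear algebra, they then all lie in one space of dimension $n+1$, or they all
contain one space of dimension $n-1$. In the first case a nonzero form vanishes on
$X^{\circ\circ}$, because $q\geq n+2$. This is absurd. In the second case a common
vector $v\neq0$ defines a nowhere vanishing vector field on $X^{\circ\circ}$, on which
each $\omega\in W$ takes the constant value $v(\omega)$. A form with a zero in
$X^{\circ\circ}$ then kills this vector field, so that zero is degenerate. This is
again absurd, and the claim is proved.

Fix such an $x_0$. The points $x\in X^\circ$ with $\dim(T_{x_0}\cap T_x)\leq n-2$ form
a dense open subset. By dimension, a general form has no zero in the rest of
$X^\circ$. Good zeros persist under small changes of the form. So we can assume that
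$x_1,\dots,x_d$ lie in this subset. Then $N_{x_0}$ spans at least two dimensions in
the cotangent space at each $x_j$, and we can choose $\omega_2,\omega_3\in N_{x_0}$ in
the adapted basis.

Now $\omega_1,\dots,\omega_{n+1}$ span at most $n-1$ dimensions at $x_0$. So they all
kill some vector $\xi\neq0$ in $T_{x_0}$. Complete the basis such that
$\omega_q(\xi)=1$ and $\omega_l(\xi)=0$ for $l<q$. For the local ring $(\OO_0,\mm_0)$
at $x_0$ this means
\begin{equation}\label{4.1}
z_q\in(\theta_1,\dots,\theta_n)+\mm_0\OO_0[z].
\end{equation}

Choose also a form $\tilde\omega_1$ with a good zero at $x_0$, and a second basis of
$W$, adapted to this single zero. Let $\tilde z$ be its variables and $\tilde\gamma$ its
cocycle from lemma \ref{t2.1}. We take the same $m$ for $\tilde\gamma$ and the
$\gamma_j$.

\bigskip
{\bf (II)} Reduce all these data modulo $p$, and take $k=1$. The second basis defines
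$R_0$ and $G_0$ at $x_0$, as in \eqref{3.3} and \eqref{3.10}. The ideal
$(\psi_1,\dots,\psi_q)$ does not depend on the basis. So the map
\[
\rho^+:\Hy^n(X,\CC)\to R_0\oplus R_1\oplus\dots\oplus R_d
\]
factors through $H^0(X,\HH^n(\KK/\zeta))$. By \eqref{3.6} its rank is at most $p^qh_0$.

Call the cocycles $z^\beta\gamma_j$ with $\beta$ admissible {\it old}. Call
$\tilde z^\beta\tilde\gamma$ {\it new} if $\beta$ is admissible and
\begin{equation}\label{4.2}
|\beta''|<\tfrac p4,\qquad|\beta|>(r-1)p+\tfrac p4 .
\end{equation}
After scaling by $1/p$, these conditions describe in the limit a region with nonempty
interior in $\R^q$. So there are at least $c\,p^q$ new cocycles for large $p$, with
$c>0$ independent of $p$.

Suppose that the images of the old and new cocycles under $\rho^+$ satisfy a
nontrivial relation. Let $M$ be the largest $|\beta|$ in it. If only old terms have
$|\beta|=M$, the lemmas \ref{t3.2} and \ref{t3.3} at $x_1,\dots,x_d$ give a
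contradiction as before. Otherwise $M>(r-1)p+p/4$. For an old term, \eqref{3.11} gives
$|\beta|-\beta_q<(r-1)p$. So an old term with $|\beta|=M$ has
$\beta_q\geq s:=\lceil p/4\rceil$, and by \eqref{4.1} its leading form vanishes in
$G_0/\mm_0^sG_0$. By lemma \ref{t3.2} at $x_0$, the leading forms of the new terms with
$|\beta|=M$ are then dependent in $G_0/\mm_0^sG_0$. This contradicts lemma \ref{t3.3}
for the second basis.

Hence $c\,p^q$ can be added to the left hand side of \eqref{3.12}. In the limit we get
$\chi(K_X)\geq d/(n+1)!+c$. \hfill$\qed$

\section{Globally generated cotangent bundles}\label{c5}

\noindent
In this chapter $\Omega^1$ is globally generated, and $\bar c_j=c_j(\Omega^1)$.
A general 1-form has only nondegenerate zeros. They are all good, and their number is
$d=\bar c_n=(-1)^ne(X)\geq0$. If some 1-form has only isolated zeros, then
$H^b(\Omega^a\otimes Q)=0$ for $a+b\neq n$ and general $Q\in\Pic^0(X)$, by
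\cite[Theorem 2]{GL1} and Serre duality. Therefore
\begin{equation}\label{5.1}
h_i=(-1)^n\chi_i=h_{n-i}\geq0,\qquad h_0=\chi(K_X),\qquad\sum_ih_i=d .
\end{equation}

\noindent{\bf Proof of theorem \ref{t1.2}:}
If $d=0$, all $h_i$ vanish and there is nothing to prove. Let $d>0$.

a) On $\{0,\dots,n\}$ a convex function is the sum of an affine function and a
nonnegative combination of the functions $i\mapsto(k-i)_+$. For affine functions
\eqref{1.9} is an equality, as both distributions are symmetric and have mass $d$.
For the others it is \eqref{1.7}.

b) Apply \eqref{1.9} and \eqref{1.5} to $\varphi(s)=e^{t(s-n/2)}$.

c) The inequality is \eqref{1.8}. We saw in chapter \ref{c2} that $q\geq n+1$. So for
$n\geq2$ equality implies $q=n+1$, by theorem \ref{t1.1} c). Conversely, let $q=n+1$.
Then there is an exact sequence $0\to T_X\to\OO^{n+1}\to K_X\to0$. Hence $d=K_X^n$, the
Todd class is $(1-e^{-K_X})/K_X$, and
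\[
\chi(K_X^{\otimes(j+1)})=d\cdot\frac{(j+1)^{n+1}-j^{n+1}}{(n+1)!}.
\]
From $\Omega^{n-i}=K_X\otimes\Lambda^iT_X$, the same sequence and \eqref{1.4} one gets
\[
\sum_ih_iy^i=(1-y)^{n+1}\sum_{j\geq0}\chi(K_X^{\otimes(j+1)})\,y^j=d\sum_iE_iy^i .
\]
\hfill$\qed$

\bigskip
\noindent{\bf Proof of theorem \ref{t1.3}:}
a) All Schur numbers of the nef bundle $\Omega^1$ are nonnegative. As a consequence, all
its Chern numbers lie between $\bar c_n\geq0$ and $\bar c_1^{\,n}=K_X^n$
\cite[2.5 and 2.6]{DPS}. So it is sufficient to prove \eqref{1.10}.

If $d=0$, some 1-form has no zero. Then $X$ is not of general type \cite{PS}, and
$K_X^n=0$. Let $d>0$. The formula of Libgober and Wood \cite{LW} for the second Bernoulli
moment, see also \cite[(1.33)]{BH}, and \eqref{5.1} give
\[
\frac n{12}\bar c_n+\frac16\bar c_1\bar c_{n-1}=\sum_i\Big(i-\frac n2\Big)^2h_i
\leq\frac{n^2}4\bar c_n .
\]
So the numbers $m_j=\bar c_1^{\,j}\bar c_{n-j}\geq d$ satisfy $m_1/m_0\leq n(3n-1)/2$.

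Let $\Lambda\subset X\times\P(W)$ be the bundle of lines in the kernel of
$W\otimes\OO\to\Omega^1$, and let $L$ be the hyperplane class of $\P(W)$. Then
$m_j=K_X^jL^{q-1-j}\cdot[\Lambda]$, and both $K_X$ and $L$ are nef on $\Lambda$. By the
inequalities of Khovanskii and Teissier \cite[1.6.4]{La} the sequence $m_0,\dots,m_n$ is
log-concave. Thus
\[
K_X^n=m_n\leq\Big(\frac{m_1}{m_0}\Big)^nm_0\leq\Big(\frac{n(3n-1)}2\Big)^nd ,
\]
and \eqref{1.8} gives \eqref{1.10}.

b) The Albanese map is unramified, so $X$ contains no rational curve. Hence the nef and
big bundle $K_X$ is ample \cite{Kaw}. It is also globally generated, so $(n+3)K_X$ is very
ample \cite[1.8.23]{La}. By a), $X$ embeds into $\P^{2n+1}$ with bounded degree. Such
manifolds form a bounded family.

c) The canonical map is a finite morphism, and its image has degree at least
$h^{n,0}-n\geq1$. Now use \eqref{1.10} and
$\chi(K_X)=h_0\leq h^{n,0}\leq(n+1)(h^{n,0}-n)$. \hfill$\qed$

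\section{Projective manifolds}\label{c6}

\noindent{\bf Proof of theorem \ref{t1.4}:}
The constants implied by $O(\cdot)$ depend only on $n$. We use induction on $n$.
For the finite set $X_0$ part a) is trivial. So we can assume that all Betti numbers and
Chern numbers of $X_0,\dots,X_{n-1}$ are $O(\eta')$.

Let $H$ be the hyperplane class. For $j\geq1$ one has
$c(T_X)|_{X_{n-j}}=c(T_{X_{n-j}})(1+H)^j$. By descending induction on $j$, this shows that
every intersection number of $H^j$ with Chern classes of $X$ is $O(\eta')$. By the Lefschetz
hyperplane theorem and Poincar\'e duality, $b_a(X)=O(\eta')$ for $a\neq n$. Therefore
\begin{equation}\label{6.1}
h^{n-i,i}(X)=(-1)^n\chi_i+O(\eta'),\qquad b_n(X)=(-1)^ne(X)+O(\eta').
\end{equation}

After a general projection or a linear embedding we have $N=2n+1$. Choose an abelian
variety $A$ of dimension $N$ and a finite morphism $\pi:A\to\P^N$. It is flat, say of degree
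$\delta$. After composing $\pi$ with a general projective transformation, the scheme
$Y=\pi^{-1}(X)$ is smooth of pure dimension $n$ \cite{Kl1}. Its normal bundle is the pullback
of that of $X$, and $T_A$ is trivial. So
\begin{equation}\label{6.2}
c(T_Y)=\pi^*\big(c(T_X)\cdot(1+H)^{-2n-2}\big).
\end{equation}
It follows that each Chern number $c_I$ satisfies
\begin{equation}\label{6.3}
\tfrac1\delta\,c_I(Y)=c_I(X)+O(\eta').
\end{equation}
By the Hirzebruch--Riemann--Roch theorem the same holds for the $\chi_i$.

Each component of $Y$ has globally generated cotangent bundle. We apply the theorems
\ref{t1.2} a) and \ref{t1.3} a) to the components and add up. Theorem \ref{t1.3} a) gives
$|c_I(Y)|\leq C_n\chi(K_Y)$, hence
\begin{equation}\label{6.4}
|c_I(X)|\leq C_n\,\chi(K_X)+O(\eta').
\end{equation}
Together with \eqref{6.1} this proves part a). In the same way \eqref{1.9} for $Y$,
\eqref{6.3} and \eqref{6.1} prove \eqref{1.12}. The last assertion is the case
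$\varphi(s)=(1-s)_+$. \hfill$\qed$

\section{Interpretation}\label{c7}

\begin{remarks}\label{t7.1}
a) For $n=2$ and $n=3$ the inequality in theorem \ref{t1.2} c) says
$\bar c_1\bar c_{n-1}\geq\bar c_n$. For $n=4$ it says
\begin{equation}\label{7.1}
\bar c_1^{\,4}+7\bar c_4\ \leq\ 4\bar c_1^{\,2}\bar c_2+3\bar c_2^{\,2}+\bar c_1\bar c_3 .
\end{equation}
This fails for the sum of a very ample line bundle and a trivial bundle of rank three. So
theorem \ref{t1.2} is not a property of globally generated bundles in general.

b) Arapura, Maxim and Wang \cite{AMW} conjecture that $(-1)^n\chi_i\geq0$ whenever
$\Omega^1$ is nef. One can ask whether even \eqref{1.9} holds in that generality. Our proof
needs global 1-forms and does not decide this. Nor does \eqref{1.9} imply the inequality
$\sum h_i^2\leq\frac12d^2$ proposed by Kr\"amer and Maculan \cite{KM}, or a sign rule for the
individual higher Bernoulli moments. The constant $C_n$ is not claimed to be sharp.
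\end{remarks}

\begin{examples}\label{t7.2}
a) $X\subset\P^{n+1}$ a hypersurface of degree $\delta$: here
$h^{n-i,i}=E_i\delta^{n+1}+O(\delta^n)$ and $\eta'=O(\delta^n)$. So the main terms in theorem
\ref{t1.4} b) cannot be improved.

b) $X$ a double cover of an abelian surface, branched along a smooth ample curve: here
$e(X)=8\chi(K_X)$, and $8>3!$. So in theorem \ref{t1.2} it is not sufficient that the Albanese
map is finite. A general 1-form has only nondegenerate zeros, but none of them is good.

c) $X$ a resolution of an ample divisor $Z$ with isolated singularities in an abelian variety
of dimension $n+1\geq3$: for each singular point let $p_g$ be the geometric genus, $\mu$ the
Milnor number and $\mu'$ the Milnor number of a general hyperplane section. The Jacobian ideal
on $Z$ has multiplicity $\mu+\mu'$ \cite{Te}. So $\chi(K_X)$ and the degree $d$ of the Gauss map
of $Z$ are
\[
\chi(K_X)=\frac{Z^{n+1}}{(n+1)!}-\sum p_g,\qquad d=Z^{n+1}-\sum(\mu+\mu'),
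\]
and \eqref{1.8} becomes $(n+1)!\sum p_g\leq\sum(\mu+\mu')$. This is a weak form of the
Durfee--Saito inequality \cite{SK}\cite{LYZ}. It explains why Saito's distribution enters with
opposite directions for manifolds and for singularities: the invariants of the singularities are
subtracted from those of a smooth divisor, which is extremal.
\end{examples}

\end{document}
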